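# Local finiteness and the number of traces of Mumford–Shah minimizers in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(u,K)$ minimize the Mumford–Shah functional in $\Omega\subset\mathbb R^N$. We prove that the components of $\Omega\setminus K$ form a locally finite family, in every dimension. For $N=3$ we prove that the number of limit values of $u$ at a point is bounded by an absolute constant. This is the finiteness assertion of De Giorgi's second conjecture on free discontinuity problems. For $N=3$ we also obtain a scale-invariant bound on the number of components, a relative isoperimetric inequality, and John escape paths. Finally, we show that De Giorgi's conjectured bound $N+1$ on the number of limit values is false for every $N\ge4$.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be open, $N\geq 2$, and $g\in L^\infty(\Omega)$. The Mumford–Shah problem is to minimize

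$$\int_{\Omega\setminus K}|\nabla u|^2+\lambda\int_\Omega|u-g|^2+\mathcal H^{N-1}(K)\tag{1.1}$$

over relatively closed sets $K\subset\Omega$ and functions $u\in H^1(\Omega\setminus K)$. For $x\in\Omega$, let $\mathcal E(x)$ be the set of limit values, or *traces*, of $u(y)$ as $y\to x$ in $\Omega\setminus K$. We study two problems about minimizers, in the form in which they are recorded in [LL].

* **De Giorgi's Conjecture 2** [DG, p. 56]. For every $x\in\Omega$, the set $\mathcal E(x)$ is finite and has at most $N+1$ elements.
* **David's question** [Da, p. 368]. For $N>2$, are the components of $\Omega\setminus K$ locally finite?

### Previous results

In the plane, local finiteness and escape paths are due to Bonnet and David [BD, Da]. Labourie and Lemenant [LL] proved De Giorgi's conjecture for $N=2$. They describe both problems as open for all $N\ge3$. The recent preprints on the Mumford–Shah conjecture [De, OA] and on escape paths and traces for the Griffith energy [LLL] are also planar.

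For $N\ge3$, the set $K$ is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension less than $N-1$ [AFP, Ri, MS], and $\nabla u$ has higher integrability [DPF]. In $\mathbb R^3$ the structure of $K$ is known where it is close to a minimal cone [Le]. These results do not bound the number of traces or components at a general singular point.

Local finiteness is known for problems without a Dirichlet term. Massari and Tamanini [MT] proved it for optimal partitions. Labourie and Teplitskaya [LT] proved it for quasiminimal sets in $\mathbb R^2$ and $\mathbb R^3$.

### Setting and results

For $v\in SBV_{\rm loc}(\Omega)$ with jump set $S_v$, put
$$E(v;U)=\int_U|\nabla v|^2+\mathcal H^{N-1}(S_v\cap U).$$
A *minimizer* is a function $u\in SBV_{\rm loc}(\Omega)$ of locally finite energy such that
$$E(u;U)+\lambda\int_U|u-g|^2\le E(v;U)+\lambda\int_U|v-g|^2$$
whenever $U$ is open and $\{u\ne v\}\Subset U\Subset\Omega$. We assume that either $\lambda=0$, or $\lambda>0$ and $|u|,|g|\le M$. We set $K=\Omega\cap\overline{S_u}$.

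Minimizing pairs of (1.1) are minimizers in this sense, with $M=\|g\|_\infty$, after an $\mathcal H^{N-1}$-null part of $K$ is discarded [DCL, AFP]. Below, $r_0>0$ depends only on $N,\lambda,M$, and $r_0=\infty$ if $\lambda=0$.

**Theorem A.** *Let $N\ge2$, and let $u$ be a minimizer with $|u|\le M$. If $B(x,100r)\subset\Omega$ and $100r\le r_0$, then at most*
$$C_N\,(1+M^2/r)^{N-1}$$
*components of $B(x,2r)\setminus K$ meet $B(x,r)$. In particular, every compact subset of $\Omega$ meets only finitely many components of $\Omega\setminus K$.*

**Theorem B.** *There is an absolute constant $C$ with the following property. Let $N=3$, let $u$ be a minimizer, and suppose that $B(x,Cr)\subset\Omega$ and $Cr\le r_0$.*

* *(a) The set $u(B(x,r)\setminus K)$ is covered by at most $C$ intervals of length $\sqrt r$. Consequently $\#\mathcal E(x)\le C$ at every point of $\Omega$.*
* *(b) At most $C$ components of $B(x,2r)\setminus K$ meet $B(x,r)$.*
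* *(c) Every set $Z\subset B(x,r)$ of finite perimeter satisfies*
$$|Z|^{2/3}+\mathcal H^2(\partial^*Z)\le C\,\mathcal H^2(\partial^*Z\setminus K).$$
* *(d) For every $y\in B(x,r)\setminus K$ there is a $1$-Lipschitz path $\gamma:[0,r]\to\Omega\setminus K$ with $\gamma(0)=y$ and $\operatorname{dist}(\gamma(t),K)\ge t/C$ for all $t$.*

*Moreover, the complement of every blow-up limit of $K$ has at most $C$ components.*

**Theorem C.** *For every $N\ge4$ there is a bounded function $g$ on the unit ball for which (1.1), with $\lambda=1$, has a minimizing pair with $\#\mathcal E(0)=2N$.*

Thus De Giorgi's conjecture is false as stated for $N\ge4$, and its finiteness assertion is true for $N=3$. We do not obtain the conjectured constant $4$ for $N=3$. Finiteness of $\mathcal E(x)$ and a scale-invariant form of Theorem A remain open for $N\ge4$.

### Method

The main idea comes from [LT]. There, the components are ordered by volume, and small components are merged either with each other or into a large one. Balancing these two comparisons improves the decay rate of the volumes, and in $\mathbb R^3$ the improvement can be iterated.

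For the Mumford–Shah functional, merging costs Dirichlet energy. Also, a single component may carry many traces. We therefore run the iteration on the sets $\{i\le u<i+1\}$ instead of the components.

To merge a set $Z$ into its neighbours, we give it a constant value $t$ and open holes in $K$ wherever the value on the other side is close to $t$. A hole of radius $s$ tolerates a mismatch of order $\sqrt s$. Averaging over $t$ therefore loses only a factor $\sqrt s$, and the iteration survives this loss when $N=3$.

Theorem C is independent of this argument. It is a short deduction from Brakke's theorem on hypercube cones [Br].

## 2. Preliminaries

We write $B_r=B(0,r)$, $\omega_N=|B_1|$, and $P(Z;U)=\mathcal H^{N-1}(\partial^*Z\cap U)$. The set of density points of $Z$ is $Z^{(1)}$. Constants $C$ depend only on $N$ unless stated otherwise. Standard facts on $BV$ functions are taken from [AFP].

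### Known regularity

A minimizer satisfies $u\in C^1(\Omega\setminus K)$ and $\mathcal H^{N-1}(K\setminus S_u)=0$. There are $C_0=C_0(N)\ge10$ and $r_0$ as above such that the following hold whenever $B(x,2r)\subset\Omega$ and $r\le r_0$.

**(R1)** We have $E(u;B(x,r))\le C_0r^{N-1}$. If $x\in K$, then $\mathcal H^{N-1}(K\cap B(x,r))\ge r^{N-1}/C_0$.

**(R2)** If $x\in K$, there is $z\in K\cap B(x,r/2)$ such that, in $B(z,r/C_0)$, the set $K$ coincides with the graph of a $\frac1{100}$-Lipschitz function over a hyperplane, and $|\nabla u|^2\le C_0/r$ off $K$.

For (R1), see [DCL] and [AFP, Lemma 7.19, Theorem 7.21]. Property (R2) is the porosity theorem of Rigot and Maddalena–Solimini [Ri, MS], combined with the gradient estimate for the Neumann problem [AFP, Theorem 7.53]. Both are collected in [DPF, Proposition 2.1] for $\lambda=0$. For the fidelity term, see [Ri] and also [PS].

### Normalization

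Decrease $r_0$ so that $4\lambda M^2r_0\le1$ when $\lambda>0$. A *normalized minimizer* is a function
$$y\mapsto r^{-1/2}u(x+ry)\quad\text{on }B_{100},\qquad\text{where } B(x,100r)\subset\Omega,\quad 100r\le r_0.$$
We again denote it by $u$, and its singular set by $K$. It satisfies (R1) and (R2) in every ball whose double lies in $B_{100}$. It also satisfies

$$E(u;B_{30})\le E(v;B_{30})+|\{u\ne v\}|\qquad\text{if }\{u\ne v\}\Subset B_{30}.\tag{2.1}$$

Indeed, before rescaling we may truncate $v$ at $\pm M$, and then the fidelity term increases by at most $4\lambda M^2|\{u\neq v\}|$.

If $u$ is normalized and $y\in B_{50}$, then $2u(y+\cdot/4)$ is also normalized. **In the rest of this section and in Sections 3–5, $u$ is a normalized minimizer.**

### Regular balls

Fix $\varepsilon=\varepsilon(N)\in(0,1/10)$ such that
$$\omega_N(289\varepsilon^2+\varepsilon)\le\tfrac12\,\omega_{N-1}5^{1-N}.\tag{2.2}$$
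A ball $B=B(z,s)$ is *regular* if:

* $z\in K$ and $s\le\varepsilon$;
* $K$ coincides in $B$ with the graph of a $\frac1{100}$-Lipschitz function over a hyperplane;
* $|\nabla u|\le\varepsilon s^{-1/2}$ in $B\setminus K$.

The two components of $B\setminus K$ are the *sides* of $B$. If $\nu$ is the unit normal of the hyperplane, the sides are star-shaped with respect to the balls $B(z\pm\frac s2\nu,\frac s{10})$, respectively. Hence each side $D$ satisfies

$$\operatorname{osc}_Du\le3\varepsilon\sqrt s\le\sqrt s<1.\tag{2.3}$$

The sides are also uniformly Lipschitz domains after scaling. The Poincaré and trace inequalities give, for every set $Z$ of finite perimeter,

$$|Z\cap D|\le\tfrac12|D|\quad\Longrightarrow\quad s^{-1}|Z\cap D|+P(Z\cap D;\mathbb R^N)\le C\,P(Z;D).\tag{2.4}$$

The next lemma is a standard consequence of porosity.

**Lemma 2.1.** *For each $\eta>0$ there are arbitrarily small $\kappa>0$, depending only on $\eta$ and $N$, such that for every $B(x,R)\subset B_{10}$ the set*
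$$S=\{z\in K\cap B(x,R):B(z,\kappa R)\text{ is not regular}\}$$
*is covered by at most $\eta\kappa^{1-N}$ balls of radius $\kappa R$ centred on $S$.*

*Proof.* By (R2), there is $b=b(N)\in(0,1/10)$ with the following property. For $y\in K\cap B_{10}$ and $0<t\le10$, there is $z\in K$ with $B(z,2bt)\subset B(y,t/2)$ such that every ball of radius at most $bt$ centred on $K\cap B(z,2bt)$ is regular.

Take $\kappa=b^m$, and put $f(t)=\mathcal H^{N-1}(K\cap\{\operatorname{dist}(\cdot,S)<t\})$. Let $\kappa R/b\le t\le R$, and let $y_1,\dots,y_n$ be a maximal $t$-separated subset of $S$. By (R1), $f(t)\le Cnt^{N-1}$.

The balls $B(z_i,2bt)$ associated with the $y_i$ are disjoint and do not meet $S$. So the balls $B(z_i,bt)$ lie in $\{bt\le\operatorname{dist}(\cdot,S)<t\}$, and
$$f(t)-f(bt)\ge n(bt)^{N-1}/C_0\ge\theta f(t)$$
for some $\theta=\theta(N)\in(0,1)$. Iterating gives $f(\kappa R)\le C(1-\theta)^mR^{N-1}$.

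By (R1), a maximal $\kappa R$-separated subset of $S$ therefore has at most $C(1-\theta)^m\kappa^{1-N}$ points. Every large $m$ works. ∎

## 3. Two ways of merging

For a set $Z\subset B_{20}$ of finite perimeter, define its *cost* by
$$c(Z)=\mathcal H^{N-1}(\partial^*Z\setminus K)+|Z|.$$

### Merging a range of values

For $A\subset\mathbb R$, let $K(A,R)$ be the set of points of $K$ that have a neighbourhood $U\subset B_R$ for which $u(U\setminus K)$ is a bounded subset of $A$.

**Lemma 3.1.** *Let $A\subset\mathbb R$, $0<d\le1$ and $R+d\le20$. Put*
$$W=\{x\in B_{R+d}\setminus K:\operatorname{dist}(u(x),A)<d\}.$$

*(i) If $A$ is bounded, there is a set $Z$ of finite perimeter with*
$$\{x\in B_R\setminus K:u(x)\in A\}\subset Z\subset W,\qquad c(Z)\le10d^{-2}|W|.$$

*(ii) For every $A$, we have $\mathcal H^{N-1}(K(A,R))\le10d^{-2}|W|$.*

*Proof.* Suppose that $Z\subset B_{20}$ has finite perimeter and that $u$ is bounded on $Z$. Then $v=u\mathbf 1_{Z^c}$ belongs to $SBV_{\rm loc}$. Up to an $\mathcal H^{N-1}$-null set, $S_v\subset(K\setminus Z^{(1)})\cup(\partial^*Z\setminus K)$. So (2.1) gives

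$$\int_Z|\nabla u|^2+\mathcal H^{N-1}(K\cap Z^{(1)})\le c(Z).\tag{3.1}$$

(i) Define
$$\zeta=(1-\operatorname{dist}(\cdot,B_R)/d)_+,\qquad\psi=(1-\operatorname{dist}(\cdot,A)/d)_+,\qquad w=\zeta^2\psi(u)^2.$$
Then $w\in SBV$ and $S_w\subset K$. By the coarea formula,
$$J:=\int_0^1c(\{w>t\})\,dt=\int|\nabla w|+\int w<\infty.$$
Applying (3.1) to $\{w>t\}$ and integrating in $t$ gives $\int w|\nabla u|^2\le J$. On the other hand,
$$|\nabla w|\le\frac2d\mathbf 1_W+\frac2d\sqrt w\,|\nabla u|\le\frac4{d^2}\mathbf 1_W+\frac12w|\nabla u|^2.$$
Thus $J\le5d^{-2}|W|+J/2$. Take $Z=\{w>t\}\setminus K$ for a suitable $t\in(0,1)$.

(ii) If $A$ is bounded, then $K(A,R)\subset K\cap Z^{(1)}$ for the set $Z$ in (i), and (3.1) applies. In general, apply this to $A\cap[-T,T]$ and let $T\to\infty$. ∎

### Merging a set into its neighbours

A regular ball $B=B(z_B,s_B)$ is *attached to $Z$* if it has a side $D_B$ with $|Z\cap D_B|\ge\frac12|D_B|$. We fix such a side and call it the *inner side*. The other side is the *outer side*; it may also meet $Z$. We fix a value $t_B$ taken by $u$ on the outer side.

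**Lemma 3.2.** *Let $Z\subset B_{20}$ have finite perimeter, with $u$ bounded on $Z$. Let $\mathcal B$ be a disjoint family of regular balls in $B_{20}$ attached to $Z$. Then, for every $t\in\mathbb R$,*

$$\sum_{B\in\mathcal B:\ |t-t_B|\le\varepsilon\sqrt{s_B}}s_B^{N-1}\le C\,c(Z).\tag{3.2}$$

*In particular, $s_B^{N-1}\le Cc(Z)$ for every $B\in\mathcal B$. If $F\subset\mathbb R$ is covered by $k$ unit intervals, then*

$$\sum_{B\in\mathcal B:\ t_B\in F}s_B^{N-1/2}\le Ck\,c(Z).\tag{3.3}$$

*Proof.* To prove (3.2), we may assume that $\mathcal B$ is finite and that $|t-t_B|\le\varepsilon\sqrt{s_B}$ for all $B\in\mathcal B$.

Apply (2.4) to the complement of $Z$. By Fubini's theorem, there is $\sigma_B\in(s_B/2,s_B)$ with
$$\mathcal H^{N-1}\big((\partial B(z_B,\sigma_B)\cap D_B)\setminus Z^{(1)}\big)\le\frac2{s_B}|D_B\setminus Z|\le C\,P(Z;D_B).$$
Put
$$Y=Z\cup\bigcup_{B\in\mathcal B}\big(D_B\cap B(z_B,\sigma_B)\big).$$
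Up to a null set, $\partial^*Y\setminus K$ lies in the union of $\partial^*Z\setminus K$ and the spherical pieces just estimated. The sets $D_B$ are disjoint and do not meet $K$. Hence
$$\mathcal H^{N-1}(\partial^*Y\setminus K)\le Cc(Z).$$

Choose a Lipschitz function $0\le\varphi\le1$ that vanishes on each $B(z_B,s_B/4)$, equals $1$ outside the balls $B(z_B,s_B/2)$, and satisfies $|\nabla\varphi|\le4/s_B$ in $B$. Our competitor is
$$v=t+\varphi\,(u-t)\mathbf 1_{Y^c}.$$
It belongs to $SBV_{\rm loc}$, because $u$ is bounded on $Z$ and on each $B$. It equals $u$ outside $Z\cup\bigcup_{\mathcal B} B$.

Up to a null set, $S_v\setminus K\subset\partial^*Y\setminus K$. Also, $v$ is constant in $B(z_B,s_B/4)$, where $K$ has area at least $\omega_{N-1}(s_B/5)^{N-1}$.

We have $|\nabla v|\le|\nabla u|$ almost everywhere, except possibly on the outer sides. On the outer side of $B$, (2.3) gives $|u-t|\le4\varepsilon\sqrt{s_B}$, so $|\nabla v|\le17\varepsilon s_B^{-1/2}$. Since $s_B\le\varepsilon$, inequality (2.1) yields
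$$\omega_{N-1}5^{1-N}\sum_{\mathcal B}s_B^{N-1}\le Cc(Z)+\omega_N(289\varepsilon^2+\varepsilon)\sum_{\mathcal B}s_B^{N-1}.$$
Now (3.2) follows from (2.2).

Taking $t=t_B$ gives the bound on $s_B$. For (3.3), integrate (3.2) over the set $\{t:\operatorname{dist}(t,F)\le1\}$, which has measure at most $3k$. Each ball with $t_B\in F$ contributes $2\varepsilon s_B^{N-1/2}$. ∎

## 4. A volume inequality and the proof of Theorem A

**Proposition 4.1.** *Let $Z\subset B_2$ have finite perimeter, with $u$ bounded on $Z$. Put $c=c(Z)$ and $\rho=c^{1/(N-1)}$. There is a disjoint family $\mathcal B$ of regular balls in $B_{10}$, attached to $Z$ and with radii at most $C_1\rho$, with the following property. If $F\subset\mathbb R$ is covered by $k\ge0$ unit intervals, then*

$$|Z|\le C\rho c+Ck\rho^{1/2}c+C\rho\sum_{B\in\mathcal B:\ t_B\notin F}\mathcal H^{N-1}(K\cap B).\tag{4.1}$$

*The constants $C_1$ and $C$ depend only on $N$.*

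*Proof.* For each $x\in Z\cap Z^{(1)}$, continuity gives a radius $R(x)\in(0,3)$ such that $Z$ fills exactly half of $B(x,R(x))$. The $5r$-covering lemma gives points $x_j$, with radii $R_j=R(x_j)$, such that the balls $B(x_j,2R_j)\subset B_8$ are disjoint and

$$|Z|\le C\sum_jR_j^N.\tag{4.2}$$

Let $\eta=\eta(N)>0$ be small, and take $\kappa<1$ from Lemma 2.1. Call $j$ *good* if some regular ball of radius $\kappa R_j$ centred on $K\cap B(x_j,R_j)$ is attached to $Z$. For each good $j$, put one such ball in $\mathcal B$. These balls are disjoint, and Lemma 3.2 bounds their radii by $C_1\rho$.

Suppose that $j$ is not good, and let $S$ be the set in Lemma 2.1 for $B(x_j,R_j)$. By (R1), $\mathcal H^{N-1}(S)\le C\eta R_j^{N-1}$. Cover $(K\cap B(x_j,R_j))\setminus S$ by balls of radius $\kappa R_j$ centred on that set, with overlap bounded in terms of $N$.

Each such ball $B'$ is regular, and $Z$ fills less than half of each of its sides. So (2.4) gives $P(Z;B')\le CP(Z;B'\setminus K)$. Together with the relative isoperimetric inequality, this yields
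$$C^{-1}R_j^{N-1}\le P(Z;B(x_j,R_j))\le C\eta R_j^{N-1}+CP(Z;B(x_j,2R_j)\setminus K).$$
The constants here do not depend on $\eta$. Fix $\eta$ small enough to absorb the first term on the right. Then
$$R_j^{N-1}\le CP(Z;B(x_j,2R_j)\setminus K).$$
In particular $R_j\le C\rho$. By disjointness, the indices that are not good contribute at most $C\rho c$ to (4.2).

The good indices contribute at most $C\sum_{\mathcal B}s_B^N$. By (3.3),
$$\sum_{t_B\in F}s_B^N\le(C_1\rho)^{1/2}\sum_{t_B\in F}s_B^{N-1/2}\le Ck\rho^{1/2}c.$$
For the remaining balls, use $s_B^N\le C\rho\,\mathcal H^{N-1}(K\cap B)$. ∎

**Corollary 4.2.** *Suppose that $u(B_{10}\setminus K)$ is covered by $k\ge1$ unit intervals. Then every set $Z\subset B_2$ of finite perimeter satisfies*

$$|Z|\le Ck\,c(Z)^{\frac{2N-1}{2N-2}}.\tag{4.3}$$

*Moreover, at most $Ck^{2N-2}$ components of $B_2\setminus K$ meet $B_1$.*

*Proof.* Take $F=u(B_{10}\setminus K)$ in (4.1), so that the last sum is empty. This gives (4.3) when $c(Z)\le1$. When $c(Z)>1$, use $|Z|\le c(Z)$.

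Let $V$ be a component of $B_2\setminus K$ that meets $B_1$, and put $m(s)=|V\cap B_s|$. Then $m(1)>0$. For $s<2$, the boundary of $V\cap B_s$ lies in $K\cup(V\cap\partial B_s)$. So this set has finite perimeter, and $c(V\cap B_s)\le m'(s)+m(s)$ for almost every $s$.

Put $p=\frac{2N-2}{2N-1}$ and $f(s)=e^sm(s)$. By (4.3), $f'\ge(f/Ck)^p$ almost everywhere in $(1,2)$. Integrating $(f^{1-p})'$ over this interval gives
$$|V|\ge C^{-1}k^{-p/(1-p)}=C^{-1}k^{-(2N-2)}.$$
The components are disjoint subsets of $B_2$, so the bound on their number follows. ∎

**Proof of Theorem A.** The normalized minimizer $r^{-1/2}u(x+r\,\cdot)$ takes its values in at most $1+2M/\sqrt r$ unit intervals. Apply Corollary 4.2. For the last assertion, note that every component of $\Omega\setminus K$ that meets $B(x,r)$ contains a component of $B(x,2r)\setminus K$ that meets $B(x,r)$. ∎

## 5. The range of a minimizer in dimension three

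In Sections 5 and 6, $N=3$. For $i\in\mathbb Z$, put
$$I_i=[i,i+1),\qquad a_i=a_i(u)=|\{x\in B_1:u(x)\in I_i\}|.$$
Let $a_1^*\ge a_2^*\ge\cdots$ be the nonincreasing rearrangement of $(a_i)$. Consider the following statement.

**H($\alpha$):** There is $C_\alpha$ such that $a_n^*\le C_\alpha n^{-\alpha}$ for all $n\ge1$ and all normalized minimizers.

**Proposition 5.1.** *H($\alpha$) holds for every $\alpha\geq1$.*

*Proof.* H(1) holds because $\sum a_i=|B_1|$.

**Step 1: an inequality between tails.** Put
$$b_i=|\{x\in B_{11}:|u(x)-i|<4\}|,$$
so that $\sum b_i\le8|B_{11}|$. List the indices with $b_i>0$ as $i_1,i_2,\dots$, in such a way that $\beta_m=b_{i_m}$ is nonincreasing. If the list is finite, extend $(\beta_m)$ by zeros and omit the corresponding terms below. Put $\tau(k)=\sum_{m>k}\beta_m$. We claim that

$$\sum_{m>n}a_m^*\le Ck\,\beta_n^{1/4}\,\tau(n)+C\beta_n^{1/2}\,\tau(k)\qquad(0\le k\le n,\ n\ge1).\tag{5.1}$$

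For $m>n$, apply Lemma 3.1(i) to the interval $I_{i_m}$, with $R=d=1$. We obtain a set $Z_m\subset B_2$ with
$$a_{i_m}\le|Z_m|,\qquad u(Z_m)\subset(i_m-1,i_m+2),\qquad c(Z_m)\le10\beta_m\le10\beta_n.$$
Let $\mathcal B_m$ be the family given by Proposition 4.1, and take $F=\bigcup_{l\le k}I_{i_l}$. Summing (4.1) over $m>n$ gives

$$\sum_{m>n}a_m^*\le\sum_{m>n}a_{i_m}\le C\big(\beta_n^{1/2}+k\beta_n^{1/4}\big)\tau(n)+C\beta_n^{1/2}\,\Sigma,\tag{5.2}$$
where
$$\Sigma=\sum_{m>n}\ \sum_{B\in\mathcal B_m:\ t_B\notin F}\mathcal H^2(K\cap B).$$

To estimate $\Sigma$, put $A=\bigcup_{l>k}(i_l-2,i_l+3)$. Let $B\in\mathcal B_m$ be a ball occurring in $\Sigma$. Its inner side meets $Z_m$. By (2.3), the values of $u$ on that side lie in $(i_m-2,i_m+3)\subset A$. Since $t_B\notin F$, we have $t_B\in I_{i_l}$ for some $l>k$. By (2.3) again, the values on the outer side also lie in $A$. Thus $K\cap B\subset K(A,10)$. Lemma 3.1(ii), with $d=1$, gives
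$$\mathcal H^2(K(A,10))\le10\,\tau(k).$$

Next, a point $z\in K$ belongs to at most $12$ of the balls occurring in $\Sigma$. Indeed, if $z$ lies in a regular ball, then $\mathcal E(z)$ is contained in two intervals of length less than $1$. If $z\in B\in\mathcal B_m$, then $z$ is in the closure of the inner side of $B$, so $\mathcal E(z)$ meets $[i_m-2,i_m+3]$. This leaves at most $12$ values of $m$, and each family $\mathcal B_m$ is disjoint.

Hence $\Sigma\le120\,\tau(k)$. Since $\tau(n)\le\tau(k)$, inequality (5.2) implies (5.1).

**Step 2: H($\alpha$) implies $\beta_n\le Cn^{-\alpha}$.** For the rest of this proof, constants may depend on $\alpha$. H($\alpha$) is equivalent to the uniform bound $\#\{i:a_i>s\}\le Cs^{-1/\alpha}$ for all $s>0$.

Cover $B_{11}$ by a fixed number $Q$ of balls $B(y_q,1/4)$ with $y_q\in B_{11}$. The functions $u_q=2u(y_q+\cdot/4)$ are normalized minimizers, and
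$$b_i\le\sum_{q=1}^Q\sum_{l=-8}^{7}a_{2i+l}(u_q).$$
If $b_i>s$, one of these terms exceeds $s/(16Q)$. So $\#\{i:b_i>s\}\le Cs^{-1/\alpha}$, as required.

**Step 3: iteration.** We use $na_{2n}^*\le\sum_{m>n}a_m^*$. From H(1) and (5.1) with $k=0$, we get $na_{2n}^*\le Cn^{-1/2}$. This proves H(3/2).

Now assume H($\alpha$) with $\alpha\ge3/2$. Then $\tau(k)\le Ck^{1-\alpha}$ for $k\ge1$, and (5.1) gives
$$na_{2n}^*\le Ck\,n^{1-5\alpha/4}+Cn^{-\alpha/2}k^{1-\alpha}.$$
Choose $k=\lfloor n^{3/4-1/\alpha}\rfloor$, which lies in $[1,n]$. The two terms then have the same order, and we obtain H($\alpha'$) with
$$\alpha'=\alpha+\frac\alpha4+\frac1\alpha-\frac34\ \ge\ \alpha+\frac14.$$
Iterating proves the proposition. ∎

A De Giorgi iteration now turns fast decay into vanishing.

**Proposition 5.2.** *The set $u(B_{1/2}\setminus K)$ is covered by at most $C$ unit intervals.*

*Proof.* Let $F$ be the union of $n$ intervals $I_i$ with the largest values of $a_i$. The integer $n$ will be an absolute constant. For $j\ge0$, put
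$$R_j=\tfrac12+2^{-j-1},\qquad h_j=\tfrac12-2^{-j-1},\qquad m_j=|\{x\in B_{R_j}:\operatorname{dist}(u(x),F)>h_j\}|.$$
By H(6), $m_0\le Cn^{-5}$. We claim that

$$m_{j+1}\le C_2\,n\,16^j\,m_j^{5/4}\tag{5.3}$$

for an absolute constant $C_2$.

Fix $j$ and put $d=2^{-j-4}$, so that $R_j-R_{j+1}=h_{j+1}-h_j=4d$. Put $\mu=10d^{-2}m_j$. For $T>0$, apply Lemma 3.1(i) with this $d$, with $R=R_{j+1}$, and with
$$A=\{t\in[-T,T]:\operatorname{dist}(t,F)>h_{j+1}\}.$$
The resulting set $Z$ lies in $B_{R_{j+1}+d}$ and has cost $c\le\mu$. On $Z$ we have $\operatorname{dist}(u,F)>h_{j+1}-d$.

If $C_1c^{1/2}>d^2$, then
$$|Z|\le c\le Cd^{-1}c^{5/4}\le Cd^{-1}\mu^{5/4}.$$

Suppose instead that $C_1c^{1/2}\le d^2$. We may assume $C_1\ge1$, so $c\le1$. Apply Proposition 4.1 with the set $F'=\{\operatorname{dist}(\cdot,F)\le1\}$, which is covered by $3n$ unit intervals.

Every $B\in\mathcal B$ has radius at most $d^2$, and its inner side meets $Z$. So $B\subset B_{R_{j+1}+2d}$, and (2.3) gives $\operatorname{dist}(u,F)>h_{j+1}-2d$ on the inner side. If $t_B\notin F'$, the same inequality holds on the outer side. For these balls,
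$$K\cap B\subset K\big(\{\operatorname{dist}(\cdot,F)>h_{j+1}-2d\},\ R_{j+1}+2d\big).$$
By Lemma 3.1(ii), the set on the right has area at most $\mu$. The balls are disjoint, so (4.1) gives
$$|Z|\le C\big(c^{3/2}+nc^{5/4}+c^{1/2}\mu\big)\le Cn\mu^{5/4}.$$

In both cases, $|Z|\le Cn\,d^{-7/2}m_j^{5/4}$. Letting $T\to\infty$ proves (5.3).

Since $nm_0^{1/4}\le Cn^{-1/4}$, we can fix an absolute $n$ for which $C_2nm_0^{1/4}\le16^{-4}$. By induction, (5.3) then gives $m_j\le16^{-4j}m_0$. Hence $\operatorname{dist}(u,F)\le1/2$ almost everywhere in $B_{1/2}$. By continuity, this holds everywhere in $B_{1/2}\setminus K$. ∎

**Proof of Theorem B(a) and (b).** Rescaling Proposition 5.2 gives the first assertion of (a). In particular, $u$ is locally bounded. For all small $r$, the set $\mathcal E(x)$ is covered by $C$ closed intervals of length $\sqrt r$. So it has at most $C$ elements.

For a normalized minimizer, cover $B_{10}$ by a fixed number of balls $B(y,1/8)$ with $y\in B_{10}$, and apply Proposition 5.2 to each $2u(y+\cdot/4)$. This shows that Corollary 4.2 applies with an absolute $k$, which proves (b). ∎

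We record the other conclusion of that corollary. For every normalized minimizer in dimension three,

$$|Z|^{4/5}\le C\,c(Z)\qquad\text{for all }Z\subset B_2\text{ of finite perimeter}.\tag{5.4}$$

## 6. Isoperimetry and escape paths

### Proof of Theorem B(c)

We first show that there is an absolute $\eta\in(0,1)$ such that, for every normalized minimizer and every set $Z$ of finite perimeter,

$$|Z\cap B_1|=\eta,\quad|Z\cap B_2|\le8\eta\quad\Longrightarrow\quad P(Z;B_2\setminus K)\ge\eta.\tag{6.1}$$

By slicing, some $\sigma\in(1,2)$ satisfies $c(Z\cap B_\sigma)\le P(Z;B_2\setminus K)+16\eta$. Then (5.4) gives
$$\eta^{4/5}\le C\big(P(Z;B_2\setminus K)+16\eta\big).$$
This implies (6.1) for small $\eta$.

Now return to the original variables, and let $Z\subset B(x,r)$. At each $y\in\partial^*Z$, the set $Z$ has density $1/2$. So there is a largest $R=R(y)>0$ with $|Z\cap B(y,R)|\ge\eta R^3$. Equality holds at this radius, $|Z\cap B(y,2R)|\le8\eta R^3$, and $R\le(\omega_3/\eta)^{1/3}r$.

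If the constant in Theorem B is large enough, the rescaling of $u$ at $(y,R)$ is normalized. Then (6.1) gives
$$P(Z;B(y,2R)\setminus K)\ge\eta R^2.$$
Choose disjoint balls $B(y_j,2R(y_j))$ such that the balls $B(y_j,10R(y_j))$ cover $\partial^*Z$. By (R1),
$$\mathcal H^2(\partial^*Z\cap K)\le C\sum_jR(y_j)^2\le C\,\mathcal H^2(\partial^*Z\setminus K).$$
The isoperimetric inequality in $\mathbb R^3$ completes the proof. ∎

### Proof of Theorem B(d)

The passage from isoperimetry to the John condition follows a principle of David and Semmes [DS], also used in [LT]. We give a direct proof, because here the same component may lie on both sides of $K$. Building the path by successively doubling the distance to $K$ goes back to [BD].

**Lemma 6.1.** *There is an absolute constant $L$ with the following property. Let $y\in\Omega\setminus K$ and $\delta=\operatorname{dist}(y,K)<\infty$, and suppose that $B(y,2L\delta)\subset\Omega$ and $L\delta\le r_0$. Then $y$ is joined to a point at distance $2\delta$ from $K$ by a path of length at most $L\delta$ that stays at distance at least $\delta/L$ from $K$.*

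*Proof.* We choose small absolute constants $\sigma,\eta,\kappa$, in this order. Translate and rescale so that $y=0$ and $\operatorname{dist}(0,K)=\sigma$. If $L$ is large, then $u$ is normalized and (c) holds for subsets of $B_1$.

Apply Lemma 2.1 to $B_2$, with $\kappa<\sigma/8$, and put $h=2\kappa$. The set $S$ is covered by at most $\eta\kappa^{-2}$ balls of radius $h$ centred on $K$. Let $G$ be the union of the concentric closed balls of radius $2h$. Then $\mathcal H^2(\partial G)\le64\pi\eta$ and $G\cap B_{\sigma/2}=\emptyset$.

**Step 1: finding the endpoint.** Let $V$ be the component of $B_1\setminus(K\cup G)$ that contains $B_{\sigma/2}$, and put $m(s)=|V\cap B_s|$. By (c),
$$m(s)^{2/3}\le C_3\big(m'(s)+64\pi\eta\big)\qquad\text{for almost every }s\in(1/2,1),$$
with $C_3$ absolute. Since $m(s)\ge|B_{\sigma/2}|$, we can choose $\eta$ in terms of $\sigma$ so that $m^{2/3}\le2C_3m'$. Integration gives $|V|\ge(12C_3)^{-3}$.

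By (R1), the set $\{p\in B_1:\operatorname{dist}(p,K)\le2\sigma\}$ has volume at most $C\sigma$. We fix $\sigma$ so that this is less than $(12C_3)^{-3}$. Then $V$ contains a point $y'$ with $\operatorname{dist}(y',K)>2\sigma$.

**Step 2: moving away from $K$.** Put $H=\{q\in B_3:\operatorname{dist}(q,K)>h/100\}$. For $p\in V$, define
$$\Gamma(p)=\{q\in H:|q-p|<h/4,\ [p,q]\cap K=\emptyset\}.$$
We claim that $\Gamma(p)$ is nonempty and lies in a single component of $H$. If $\operatorname{dist}(p,K)\ge h/2$, then $\Gamma(p)=B(p,h/4)$ and the claim is clear.

Otherwise, take $z\in K$ with $|z-p|<h/2$. Since $p\notin G$, we have $z\notin S$, so $B(z,h)$ is regular. Orient its normal $\nu$ towards the side containing $p$. The convex set
$$U=\{q\in B(z,\tfrac{19}{20}h):(q-z)\cdot\nu>h/10\}$$
lies in $H$, and $p+\frac h5\nu\in U\cap\Gamma(p)$.

Any $q\in\Gamma(p)$ lies in $B(z,3h/4)$, on the same side as $p$. The segment from $q$ to $q+\frac h5\nu$ stays in $B(z,\frac{19}{20}h)$, and the distance to the graph does not decrease along it. So this segment lies in $H$, and it ends in $U$. This proves the claim.

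If $q\in\Gamma(p)$, then $q\in\Gamma(p')$ for all $p'$ near $p$. So the component of $H$ containing $\Gamma(p)$ is locally constant in $p$, and hence constant on $V$. Since $0\in\Gamma(0)$ and $y'\in\Gamma(y')$, there is a path from $0$ to $y'$ in $H$.

**Step 3: bounding the length.** Take a grid of closed cubes of diameter $h/200$, and keep those that meet this path. There are at most $Ch^{-3}$ of them. Their union is connected and stays at distance at least $h/200$ from $K$. It therefore contains a path from $0$ to $y'$ of length at most $Ch^{-2}$. Stop this path when its distance to $K$ first equals $2\sigma$. ∎

To prove (d), put $\delta_j=2^j\operatorname{dist}(y,K)$. Starting from $y$, apply Lemma 6.1 successively for as long as $\delta_j<r$. The total length of the resulting paths is at most $2Lr$. So the hypotheses of the lemma hold at each step if the constant in Theorem B is large enough.

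Concatenate the paths, parametrize by arclength, and extend by a constant after the last endpoint. On the piece with index $j$ we have $t\le2L\delta_j$, and therefore
$$\operatorname{dist}(\gamma(t),K)\ge\delta_j/L\ge t/(2L^2).$$
The last endpoint is at distance at least $r$ from $K$. Restricting $\gamma$ to $[0,r]$ proves (d). ∎

### Blow-up limits

Let $K_\infty$ be a local Hausdorff limit of sets $(K-x_n)/r_n$, where $x_n\to x\in\Omega$ and $r_n\to0$. By (d) and the Arzelà–Ascoli theorem, every $y\notin K_\infty$ is the starting point of a $1$-Lipschitz path $\gamma:[0,\infty)\to\mathbb R^3$ with $\operatorname{dist}(\gamma(t),K_\infty)\ge t/C$.

So each component of $\mathbb R^3\setminus K_\infty$ contains a ball of radius $R/C$ inside $B_{3R}$, for all large $R$. Comparing volumes shows that there are at most $(3C)^3$ components. This completes the proof of Theorem B. ∎

## 7. Failure of the bound $N+1$

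Let $\ell_0:\mathbb R^N\to\{1,\dots,2N\}$ assign a different label to each of the $2N$ cones
$$\{x:\pm x_i>|x_j|\text{ for all }j\ne i\}.$$
We use the following result, which is proved by a paired calibration.

**Brakke's theorem** [Br]. *For $N\ge4$, this partition minimizes interface area. That is,*
$$\mathcal H^{N-1}(S_{\ell_0}\cap B_R)\le\mathcal H^{N-1}(S_\ell\cap B_R)$$
*whenever $\ell\in BV_{\rm loc}(\mathbb R^N;\{1,\dots,2N\})$ and $\{\ell\ne\ell_0\}\Subset B_R$.*

The idea of obtaining Mumford–Shah minimizers from minimal partitions with widely separated values appears in [ABD]. Since (1.1) has no boundary condition, we first remove the boundary condition from Brakke's theorem.

**Lemma 7.1.** *For $N\geq4$ and every $\ell\in BV(B_1;\{1,\dots,2N\})$,*
$$\mathcal H^{N-1}(S_{\ell_0}\cap B_1)\le\mathcal H^{N-1}(S_\ell\cap B_1)+C\,|\{\ell\ne\ell_0\}\cap B_1|.$$

*Proof.* Extend $\ell$ to $B_2$ by setting $\ell(x)=\ell(x/|x|^2)$ for $1<|x|<2$. The extension is in $BV(B_2)$, and its two traces on $\partial B_1$ agree. The function $\ell_0$ is invariant under this inversion.

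Apply Brakke's theorem to the function equal to $\ell$ in $B_s$ and to $\ell_0$ outside. For almost every $s\in(0,2)$, this gives

$$\mathcal H^{N-1}(S_{\ell_0}\cap B_s)\le\mathcal H^{N-1}(S_\ell\cap B_s)+\mathcal H^{N-1}(\{\ell\ne\ell_0\}\cap\partial B_s).\tag{7.1}$$

Define
$$\phi(s)=\min\{1,\tfrac32-s\}\ \text{ on }[0,1],\qquad\phi(s)=s^{2-2N}\big(\tfrac1s-\tfrac12\big)\ \text{ on }[1,2].$$
This function is Lipschitz and nonincreasing, with $\phi(2)=0$. It satisfies
$$\phi(s)+s^{2-2N}\phi(1/s)=1\qquad\text{for }\tfrac12\le s\le1.$$
The inversion multiplies the $(N-1)$-dimensional area element at $x$ by $|x|^{2-2N}$. Therefore
$$\int_{S_\ell\cap B_2}\phi(|x|)\,d\mathcal H^{N-1}=\mathcal H^{N-1}(S_\ell\cap B_1),$$
and the same identity holds for $\ell_0$.

Multiply (7.1) by $-\phi'(s)$ and integrate over $(0,2)$. The last term contributes at most $C|\{\ell\ne\ell_0\}\cap B_2|\le C|\{\ell\ne\ell_0\}\cap B_1|$. ∎

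**Proof of Theorem C.** Take $\Omega=B_1$, $\lambda=1$ and $g=T\ell_0$, with $T=T(N)$ large. Let $v\in SBV(B_1)$ have finite energy, and put
$$D=\int_{B_1}\big(|\nabla v|^2+|v-g|^2\big).$$
For $\theta\in(1/3,2/3)$, define
$$\ell^\theta=1+\sum_{i=1}^{2N-1}\mathbf 1_{\{v>T(i+\theta)\}}.$$
We have $\ell^\theta=\ell_0$ wherever $|v-g|<T/3$. Hence $|\{\ell^\theta\ne\ell_0\}|\le9D/T^2$.

The thresholds $T(i+\theta)$ are at distance at least $T/3$ from every value of $g$. So the coarea formula gives
$$\int_{1/3}^{2/3}\mathcal H^{N-1}(S_{\ell^\theta}\setminus S_v)\,d\theta\le\frac1T\int_{\{|v-g|\ge T/3\}}|\nabla v|\le\frac3{T^2}\int_{B_1}|\nabla v|\,|v-g|\le\frac{3D}{2T^2}.$$
Choose $\theta$ with $\ell^\theta\in BV(B_1)$ and $\mathcal H^{N-1}(S_{\ell^\theta}\setminus S_v)\le9D/(2T^2)$. For large $T$, Lemma 7.1 gives
$$\mathcal H^{N-1}(S_g\cap B_1)\le\mathcal H^{N-1}(S_v)+CD/T^2\le\mathcal H^{N-1}(S_v)+D.$$
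The left side is the energy of $g$, and the right side is the energy of $v$. So $u=g$ minimizes the functional in $SBV(B_1)$.

After truncation, every admissible pair $(v,K')$ of finite energy gives an $SBV$ function whose jump set lies in $K'$ up to a null set [AFP, Proposition 4.4]. Thus $(g,B_1\cap\overline{S_g})$ is a minimizing pair for (1.1). Its set of traces at the origin is $\{T,2T,\dots,2NT\}$, which has $2N>N+1$ elements. ∎
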